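\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\teil}[1]{\par\smallskip\noindent\underline{\bf #1}\ }

\begin{document}
\title[Spectral gap and orbits for origamis]{A uniform spectral gap and an orbit classification for origamis of bounded genus and primitive degree}
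\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H30, 32G15, 11F72, 05C48}
\keywords{Teichm\"uller curves, Veech groups, origamis, expanders, Hurwitz spaces}

\begin{abstract}
Every origami covers the torus defined by its absolute periods. We show that if the genus and the degree of this covering are bounded, then the Veech groups have a uniform spectral gap. In particular, the origamis of a given genus with solvable monodromy give a family of expanders. We also prove an irreducibility theorem for Hurwitz spaces over torsion points. It reduces the $\SL_2(\ZZ)$-orbits of these origamis to congruence conditions and finitely many topological data.
\end{abstract}
\maketitle

\section{Origami curves in a fixed genus}\label{intro}

An origami $O$ is a finite covering $p:\bar X\to E$ of the torus $E=\RR^2/\ZZ^2$ by a closed connected surface, unramified outside $0$. The group $G:=\SL_2(\ZZ)$ acts on the isomorphism classes of origamis by $p\mapsto\gamma\circ p$. Schmith\"usen \cite{Sc} identified the Veech group $\Gamma(O)$ with the stabilizer of $O$ and derived an algorithm that lists its cosets. The quotient $\HH/\Gamma(O)$ describes the Teichm\"uller curve of $O$. Lochak \cite{Lo} proposed these curves as one-dimensional relatives of dessins d'enfants.

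Little can be true of all these groups at once. Every subgroup of finite index in $\Gamma(2)$ that contains $-I$ is a Veech group \cite{EM}. Hence the bottom $\lambda_1$ of the nonzero Laplace spectrum of $\HH/\Gamma(O)$ can be arbitrarily small; explicit examples with $\lambda_1<1/4$ are given in \cite{MW}. If the genus is fixed, there are two basic questions. What are the $G$-orbits? Is $\lambda_1$ bounded below, as it is for congruence groups by Selberg's theorem \cite{Se}?

The orbits in the stratum $\cH(2)$ were found in \cite{HL} and \cite{Mc}. For $\cH(1,1)$ they are the subject of the parity conjecture, several cases of which were proved by Duryev \cite{Du}. The second question is equivalent to asking whether the coset graphs are expanders. McMullen conjectured this for $\cH(2)$; see \cite{JM} for evidence. Each single $\SL_2(\RR)$-orbit closure has a spectral gap \cite{AG}, but that theorem gives no uniformity.

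Let $\Lambda=p_*H_1(\bar X,\ZZ)\subseteq\ZZ^2$ be the lattice of absolute periods. Then $p$ factors as
\[\bar X\longrightarrow \RR^2/\Lambda\longrightarrow E .\]
We call the degree $d$ of the first map the \emph{primitive degree} of $O$. In genus $g\geq 2$ this map has up to $2g-2$ branch points. They are torsion points, and their orders and relative positions are arbitrary.

In this article we answer both questions for origamis of bounded genus and bounded primitive degree. There is no condition on the ramification, on the monodromy group or on the branch points. In a fixed genus this covers all origamis whose monodromy group does not involve a large alternating group (Corollary~\ref{solvable}). We do not treat unbounded $d$, so the conjecture for $\cH(2)$ is not covered.

Up to conjugation and bounded index, the Veech groups in question are congruence groups. This does not settle either question, since a double covering of an expander can be disconnected or almost disconnected. The idea of the proof is as follows. In suitable coordinates a power of the horizontal twist acts on our origamis as it acts on a congruence quotient of $G$. The same holds for the vertical twist, in other coordinates, and the change of coordinates has boundedly many pieces. But in a congruence representation of large level, a vector almost fixed by one twist is almost orthogonal to a vector almost fixed by the other. So an almost invariant function must be visible at a bounded level, and there it can be determined.

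The spectral gap depends on a flattening theorem for $\SL_2(\ZZ/N\ZZ)$, which we quote from a preprint of X.~Zhang \cite{Zh} as Theorem~\ref{zhang}. The results on orbits do not use it.

\section{Veech groups in families of torus coverings}\label{families}

We write $\Gamma(n)$ for the principal congruence subgroup of level $n$. The first result is the following.

\begin{thm}\label{gap}
For all $g$ and $d$ there is an $\varepsilon>0$ such that
\[\lambda_1\bigl(\HH/(\Gamma(O)\cap\Gamma(n))\bigr)\geq\varepsilon\]
for every origami $O$ of genus at most $g$ and primitive degree at most $d$, and for every $n\geq1$. Equivalently, the coset graphs of these groups in $\SL_2(\ZZ)$ form a family of expanders.
\end{thm}

The second result needs some notation. A \emph{form} $\ell\in\ZZ^k$ defines the $G$-equivariant map $E^k\to E$, $P\mapsto\sum\ell_jP_j$. A \emph{linear subgroup} of $E^k$ is the common zero set of a set of forms. For a finite set $\cL$ of nonzero forms put
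\[U=U_\cL:=\{P\in E^k\mid \ell(P)\neq0\text{ for all }\ell\in\cL\}.\]
An \emph{equivariant covering} is a finite unramified covering $\pi:Y\to U$ together with an action of $G$ on $Y$ by homeomorphisms that commutes with $\pi$. We allow $Y$ to be disconnected. Hurwitz spaces are the main examples.

Let $\Sigma$ be a linear subgroup. Two points of $Y$ over the same point of $\Sigma$ are \emph{$\Sigma$-linked} if they are joined by a path whose image is a loop in $\Sigma\cap U$ that is contractible in $E^k$.

\begin{thm}\label{orbits}
For every equivariant covering $\pi:Y\to U$ there is a finite set $\cS$ of linear subgroups, with $E^k\in\cS$, that has the following property. Let $P\in U$ be a torsion point and let $\Sigma$ be minimal among the members of $\cS$ containing $P$. Then any two $\Sigma$-linked points over $P$ lie in the same $\Gamma(n)$-orbit, for every $n\geq1$.
\end{thm}

This is a geometric counterpart of Zannier's version of Hilbert's irreducibility theorem at torsion points \cite{Za}, with $\SL_2(\ZZ)$ in the role of the Galois group. In this section we explain what Theorem~\ref{orbits} says about origamis and prove both theorems. One estimate is postponed to Section~\ref{averages}.

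\subsection{Origamis, Hurwitz spaces and linked points}\label{settings}

Let $U\subseteq E^k$ be the set of those $P$ for which $P_0:=0,P_1,\ldots,P_k$ are distinct. Let $\cH_{d,k}$ be the set of pairs $(P,[\varphi])$, where $[\varphi]$ is the isomorphism class of a connected covering $\varphi:\bar X\to E$ of degree $d$ that is unramified outside $P_0,\ldots,P_k$. Moving these points by small isotopies makes $\cH_{d,k}$ a finite covering of $U$. It is equivariant for the action $\gamma(P,[\varphi])=(\gamma P,[\gamma\circ\varphi])$.

\begin{lem}\label{hurwitz}
Let $O$ have genus $g$ and primitive degree $d$. There are $k\leq 2g$, a point $y\in\cH_{d,k}$ over a torsion point, and an integer matrix $M$ of determinant $m>0$, such that for all $n$
\[M\bigl(\Stab(y)\cap\Gamma(mn)\bigr)M^{-1}\subseteq\Gamma(O)\cap\Gamma(n).\]
\end{lem}

\begin{proof}
Write $\Lambda=M\ZZ^2$ with $\det M>0$. Then $p=M\circ\varphi$, where $\varphi:\bar X\to E$ has degree $d$ and its branch points lie in the kernel of $M:E\to E$. If there are branch points, we translate $\varphi$ by an element of this kernel so that one of them is $0$. Numbering the others gives $y$.

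Let $\gamma\in\Stab(y)\cap\Gamma(mn)$. Then $M\gamma M^{-1}\in\Gamma(n)$, and $\gamma\circ\varphi=\varphi\circ h$ for a homeomorphism $h$ of $\bar X$. Hence $M\gamma M^{-1}\circ p=p\circ h$.
\end{proof}

The map $\varphi$ is obtained by integrating the differential of $\bar X$ modulo its periods. Up to $G$ and translations it is therefore determined by the $\GL_2^+(\RR)$-orbit of the closed translation surface $\bar X$, and it determines this orbit. So, up to renumbering the branch points, the classification of origami curves is the classification of the finite $G$-orbits in the spaces $\cH_{d,k}$.

Now let $\pi:Y\to U$ be any equivariant covering. Let $\Sigma$ be the zero set of a subgroup $K\subseteq\ZZ^k$. A splitting of $\ZZ^k/K$ into a free and a finite part gives a $G$-equivariant isomorphism
\begin{equation}\label{product}
\Sigma=\mathrm{Hom}(\ZZ^k/K,E)\cong E^j\times F,\qquad F\text{ finite}.
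\end{equation}
Let $Y_\Sigma^\flat$ be the set of classes of $\Sigma$-linked points, and write $y^\flat$ for the class of $y$. This is a covering of $\Sigma\cap U$ on which $G$ acts.

If a component $\Sigma_0$ of $\Sigma$ meets $U$, then $\Sigma_0\setminus U$ has real codimension two. So $\pi_1(\Sigma_0\cap U)\to\pi_1(\Sigma_0)$ is onto. By definition its kernel acts trivially on the fibres of $Y^\flat_\Sigma$. Hence $Y^\flat_\Sigma$ extends, with its $G$-action, to an unramified covering of these components. In other words, it is a dense open subset of a finite union of tori on which $G$ acts by affine maps.

\begin{cor}[to Theorem \ref{orbits}]\label{meaning}
Let $P$ and $\Sigma$ be as in Theorem~\ref{orbits} and let $y\in\pi^{-1}(P)$.
\begin{enumerate}
\item The orbit $Gy$ is the full preimage of the orbit $Gy^\flat\subseteq Y_\Sigma^\flat$.
\item $\Stab(y)$ and $\Stab(y^\flat)$ have the same image in $\SL_2(\ZZ/n\ZZ)$ for all $n$. If $y$ is $\Sigma$-linked to another point, then $\Stab(y)$ is not a congruence group.
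\item There are a subgroup $G_0$ of finite index in $G$ and an integer $c\geq 1$, depending only on $Y$, such that $G_0\cap\Gamma(cN)$ fixes $y^\flat$ whenever $NP=0$.
\end{enumerate}
\end{cor}

\begin{proof}
Parts 1 and 2 follow at once from the theorem, because $G$ preserves the relation of being $\Sigma$-linked.

For part 3, choose in each of the tori above an origin lying over $\{0\}\times F$. Do this for all $\Sigma\in\cS$, and let $G_0$ be the subgroup fixing all these origins. Each torus is of the form $\RR^{2j}/\Lambda'$ with $\Lambda'\subseteq\ZZ^{2j}$, and $G_0$ acts on it linearly. Choose $c$ such that $c\ZZ^{2j}\subseteq\Lambda'$ in all cases.
\end{proof}

Thus the infinitely many orbits over torsion points are described by finitely many affine actions on tori.

\subsection{Horizontal and vertical sheets}\label{sheets}

Put $V:=(\RR/\ZZ)^k$. We write a point of $E^k$ as $(a,b)\in V\times V$, where $a$ collects the first and $b$ the second coordinates. The matrices
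\[T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad T'=\begin{pmatrix}1&0\\1&1\end{pmatrix}\]
generate $G$. They act by $T(a,b)=(a+b,b)$ and $T'(a,b)=(a,b+a)$.

\begin{defn}
Let $\pi:Y\to U_\cL$ be an equivariant covering. A \emph{chamber} is a component of $\{x\in V\mid\ell(x)\neq0\text{ for all }\ell\in\cL\}$. There are finitely many chambers. For chambers $A$ and $B$, the sets $V\times B$ and $A\times V$ lie in $U_\cL$. The components of $\pi^{-1}(V\times B)$ are the \emph{horizontal sheets}, and those of $\pi^{-1}(A\times V)$ are the \emph{vertical sheets}. The covering is \emph{split} if $\pi$ is injective on every sheet.
\end{defn}

\begin{lem}\label{split}
Let $\pi:Y\to U_\cL$ be an equivariant covering, and let $\Sigma=E^j\times F$ be a linear subgroup that meets $U_\cL$, with $j\geq1$. There are a finite set $\cL'\subseteq\ZZ^j\setminus\{0\}$ and an integer $m\geq1$ such that
\[\tilde Y:=\{(y,Q)\in Y\times U_{m\cL'}\mid \pi(y)\in\{mQ\}\times F\}\]
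is a split equivariant covering of $U_{m\cL'}\subseteq E^j$.
\end{lem}

\begin{proof}
On $\Sigma$ each $\ell\in\cL$ has the form $\ell(Q,e)=\ell'(Q)+\ell''(e)$ with $\ell'\in\ZZ^j$. Let $F'$ be the set of $e\in F$ such that $\ell''(e)\neq0$ whenever $\ell'=0$. Let $\cL'$ consist of the coordinate forms and the nonzero forms $|F|\,\ell'$. Then
\[U_{\cL'}\times F'\subseteq\Sigma\cap U_\cL\subseteq E^j\times F'.\]
So $Y':=\pi^{-1}(U_{\cL'}\times F')$ is an equivariant covering of $U_{\cL'}$, say of degree $D$. Put $m:=D!$. Then $\tilde Y$ is the pullback of $Y'$ under multiplication by $m$.

Write $V=(\RR/\ZZ)^j$. The chambers for $\cL'$ and for $m\cL'$ are convex subsets of $(0,1)^j$. Multiplication by $m$ sends a chamber $\tilde B$ for $m\cL'$ into a chamber $B$ for $\cL'$. The induced map $\pi_1(V\times\tilde B)\to\pi_1(V\times B)$ is multiplication by $m$ on $\ZZ^j$. The $m$-th power of a permutation of $D$ points is trivial, so $\tilde Y$ is trivial over $V\times\tilde B$. The vertical case is the same.
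\end{proof}

A \emph{congruence set over $U$} is a transitive $G$-set $\Omega$ on which some $\Gamma(N)$ acts trivially, together with an equivariant map $P:\Omega\to U$. A sequence $(\Omega_i)$ of congruence sets is \emph{generic} if, for each form $\ell\neq0$, the function $\ell\circ P$ has no zero on $\Omega_i$ for all large $i$. By equivariance it suffices to check this at one point of each $\Omega_i$.

\begin{lem}\label{generic}
Let $(\Omega_i)$ be generic.
\begin{enumerate}
\item Let $p_i$ be probability measures on $\Omega_i$ with $\|\gamma p_i-p_i\|_1\to0$ for all $\gamma\in G$. Then for every form $\ell\neq0$, the $p_i$-measures of $P^{-1}\{\ell(b)=0\}$ and of $P^{-1}\{\ell(a)=0\}$ tend to $0$.
\item Fix $q\geq 1$ and let $z_i\subseteq\Omega_i$ be an orbit of $\Gamma(q)$. Then the image under $P$ of the uniform measure on $z_i$ converges to the Haar measure of $E^k$.
\end{enumerate}
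\end{lem}

\begin{proof}\leavevmode
\teil{1.} The translates of $\{\ell(b)=0\}$ under the powers of $T'$ are the sets $\{\ell(b)+r\ell(a)=0\}$. A point lying in two of them, for $r\neq r'$, is a zero of the form $(r-r')\ell$. So any fixed number $J$ of them have disjoint preimages in $\Omega_i$ for large $i$. These preimages have the same measure up to $o(1)$, so the upper limit is at most $1/J$. For $\{\ell(a)=0\}$ use $T$.

\teil{2.} Let $\chi(a,b)=\exp\bigl(2\pi\sqrt{-1}\,(\ell(a)+\ell'(b))\bigr)$ be a nontrivial character. By symmetry assume $\ell\neq0$. The sum of $\chi\circ P$ over an orbit of $T^q$ vanishes unless $q\ell(b)=0$ on that orbit. By part 1 the points with $q\ell(b)=0$ form a proportion $o(1)$ of $\Omega_i$. They also form a proportion $o(1)$ of $z_i$, since $|z_i|\geq|\Omega_i|/[G:\Gamma(q)]$. Now apply Weyl's criterion.
\end{proof}

\subsection{Which functions are almost invariant?}\label{almost}

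A \emph{congruence representation} is a finite-dimensional unitary representation $\rho$ of $G$ that is trivial on some $\Gamma(N)$. For $\gamma\in G$ let $\Pi_\gamma$ be the orthogonal projection onto the vectors fixed by $\gamma$, and put
\[M_{\gamma,R}:=\frac1R\sum_{r=1}^R\rho(\gamma^r).\]
The following estimate is proved in Section~\ref{averages}. Only its second part uses \cite{Zh}.

\begin{prop}\label{angle}
Let $w\geq2$, $u=T^w$, $v=T'^{\,w}$ and $\eta>0$.
\begin{enumerate}
\item There is a $q$ such that $\|\Pi_u\Pi_v\|\leq\eta$ in every congruence representation without nonzero $\Gamma(q)$-fixed vectors.
\item There are $q$ and $R$ such that $\|M_{u,R}M_{v,R}\|\leq\eta$ in every congruence representation without nonzero $\Gamma(q)$-fixed vectors.
\end{enumerate}
\end{prop}

For an equivariant covering $Y\to U$ and a congruence set $\Omega$ over $U$ put
\[Y_\Omega:=\{(y,\omega)\in Y\times\Omega\mid\pi(y)=P(\omega)\}.\]
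We give each point of $\Omega$ and of $Y_\Omega$ the mass $1/|\Omega|$ and use the corresponding inner products on real functions. Let $\cC(\Omega)$ be the space of $G$-invariant functions on $Y_\Omega$ that depend only on $\omega$ and on the connected component of $Y$ containing $y$.

\begin{prop}\label{main}
Let $Y\to U$ be split, let $(\Omega_i)$ be generic, and let $f_i$ be functions of norm $1$ on $Y_{\Omega_i}$ that are orthogonal to $\cC(\Omega_i)$.
\begin{enumerate}
\item Only finitely many $f_i$ are $G$-invariant.
\item It is impossible that $\|\gamma f_i-f_i\|\to0$ for all $\gamma\in G$.
\end{enumerate}
\end{prop}

\begin{proof}
We treat both parts together; each uses only the corresponding part of Proposition~\ref{angle}. Suppose that $\|\gamma f_i-f_i\|\to0$ for all $\gamma$. For part 1 suppose, after passing to a subsequence, that all $f_i$ are invariant.

Let $D$ be the degree of $Y$ and put $w:=2\cdot D!$. Since $T$ permutes the $D$ sheets over each set $V\times B$, the element $u=T^w$ preserves every horizontal sheet. Likewise $v=T'^{\,w}$ preserves every vertical sheet.

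\teil{Step 1: $f_i$ is visible at a bounded level.}
For a sheet $h$ define a function $F_{h,i}$ on $\Omega_i$ as follows. If $h$ contains a point $y$ over $P(\omega)$, this point is unique and we put $F_{h,i}(\omega):=f_i(y,\omega)$. Otherwise we put $F_{h,i}(\omega):=0$. Then $\|F_{h,i}\|\leq1$. For $h$ horizontal and $h'$ vertical we have
\begin{equation}\label{sheetinv}
\|uF_{h,i}-F_{h,i}\|\leq\|uf_i-f_i\|,\qquad \|vF_{h',i}-F_{h',i}\|\leq\|vf_i-f_i\|.
\end{equation}

Call the components of the sets $\pi^{-1}(A\times B)$ \emph{cells}, and let $L$ be their number. A cell $C$ lies in exactly one horizontal sheet $h$ and one vertical sheet $h'$. Both sheets agree with $C$ over $A\times B=(V\times B)\cap(A\times V)$. Hence
\[\langle F_{h,i},F_{h',i}\rangle=\|f_i\mathbf 1_C\|^2 .\]
Summing $f_i^2/|\Omega_i|$ over the fibres of $Y_{\Omega_i}\to\Omega_i$ gives probability measures $p_i$ with $\|\gamma p_i-p_i\|_1\leq2\|\gamma f_i-f_i\|$. By Lemma~\ref{generic}(1) the mass of $f_i^2$ outside the cells tends to $0$. So along a subsequence there are fixed $h$ and $h'$ with
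\[\langle F_{h,i},F_{h',i}\rangle\geq\frac1{2L}.\]

Apply Proposition~\ref{angle} with $\eta=1/(4L)$. Let $\Phi$ be $\Pi_u\Pi_v$ for part 1 and $M_{u,R}M_{v,R}$ for part 2, acting on the functions on $\Omega_i$. Let $\mathsf E$ be the orthogonal projection onto the $\Gamma(q)$-invariant functions. It commutes with $G$, hence with $\Phi$. By \eqref{sheetinv},
\[\langle F_{h,i},F_{h',i}\rangle=\langle F_{h,i},\Phi F_{h',i}\rangle+o(1)\leq\|\mathsf EF_{h,i}\|+\eta+o(1).\]
Therefore
\begin{equation}\label{visible}
\liminf_i\|\mathsf EF_{h,i}\|\geq\frac1{4L}.
\end{equation}

\teil{Step 2: Passing to a limit.}
The $G$-sets $\Gamma(q)\backslash\Omega_i$ fall into finitely many isomorphism classes. Along a subsequence we identify them with one $G$-set $Z$. Write $z(\omega)\in Z$ for the orbit of $\omega$.

Let $\sigma_i$ be the image of our measure on $Y_{\Omega_i}$ under $(y,\omega)\mapsto(y,z(\omega))$. Let $\sigma$ be the product of the lift to $Y$ of the Haar measure of $E^k$ with the uniform probability measure on $Z$. By Lemma~\ref{generic}(2), $\sigma_i(\psi)\to\sigma(\psi)$ for all continuous $\psi$ of compact support on $Y\times Z$. All these measures have total mass $D$. So the convergence holds on the space $\cB$ of bounded measurable functions that are continuous $\sigma$-almost everywhere. This space is $G$-invariant. It contains the locally constant functions and the indicator functions of the sets $h\times\{z\}$.

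For $\psi\in\cB$ write $\psi_i(y,\omega):=\psi(y,z(\omega))$. By the Cauchy--Schwarz inequality,
\[\limsup_i|\langle f_i,\psi_i\rangle|\leq\|\psi\|_{L^2(\sigma)}.\]
Take a subsequence along which $\langle f_i,\psi_i\rangle$ converges for all $\psi$ in a countable $L^2$-dense subset of $\cB$. Then there is an $f\in L^2(\sigma)$ with
\begin{equation}\label{limit}
\langle f_i,\psi_i\rangle\longrightarrow\int f\psi\,d\sigma\qquad\text{for all }\psi\in\cB .
\end{equation}
Since $\sigma$ is $G$-invariant and the $f_i$ are almost invariant, $f$ is $G$-invariant.

\teil{Step 3: The limit vanishes.}
Fix $z\in Z$. The function $f(\cdot,z)$ is invariant under $u^q$ and $v^q$. On a horizontal sheet, identified with $V\times B$, the map $u^q$ is $(a,b)\mapsto(a+qwb,b)$. For almost every $b$ this is an ergodic translation of $V$. So, up to null sets, $f(\cdot,z)$ depends only on $b$ on each horizontal sheet. In the same way it depends only on $a$ on each vertical sheet. It is thus constant on every cell, and hence on every sheet.

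The sheets are open. The complement of their union is the preimage of the finitely many sets $\{\ell(a)=\ell'(b)=0\}$ with $\ell,\ell'\in\cL$. These have codimension two, so removing them disconnects no component of $Y$. Hence $f(\cdot,z)$ is almost everywhere constant on each component of $Y$.

So $f$ is represented by a locally constant $G$-invariant function $\psi$. Then $\psi_i\in\cC(\Omega_i)$, so $\langle f_i,\psi_i\rangle=0$, and \eqref{limit} gives $f=0$. Applying \eqref{limit} to the indicator functions of the sets $h\times\{z\}$ shows that the mean of $F_{h,i}$ over each $\Gamma(q)$-orbit tends to $0$. This contradicts \eqref{visible}.
\end{proof}

\subsection{Proof of the two theorems}

\begin{proof}[Proof of Theorem \ref{orbits}]
Let $\Sigma$ be a linear subgroup. We claim that there are finitely many linear subgroups of $\Sigma$ of smaller dimension such that, over every torsion point of $\Sigma\cap U$ outside them, $\Sigma$-linked points are $\Gamma(n)$-equivalent for all $n$. This is trivial if $\Sigma$ is finite or does not meet $U$. Otherwise write $\Sigma=E^j\times F$ and take $\cL'$, $m$ and $\tilde Y$ from Lemma~\ref{split}.

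Suppose the claim fails. Then there are torsion points $(Q_i,e_i)\in\Sigma\cap U$, $\Sigma$-linked points $y_i,y_i'$ over them, and integers $n_i$ with $y_i'\notin\Gamma(n_i)y_i$, such that every nonzero form on $E^j$ vanishes at only finitely many $Q_i$. We may assume that $Q_i\in U_{\cL'}$. Choose $\tilde Q_i$ with $m\tilde Q_i=Q_i$.

The loop that links $y_i$ to $y_i'$ lies in $E^j\times\{e_i\}$. It is contractible there, because the fundamental group of a subtorus injects. After a small homotopy it lies in $U_{\cL'}\times\{e_i\}$. It then lifts under multiplication by $m$ to a \emph{closed} path at $\tilde Q_i$. Hence $(y_i,\tilde Q_i)$ and $(y_i',\tilde Q_i)$ lie in the same component of $\tilde Y$.

Let $N_i$ be a common multiple of $n_i$ and of the order of $\tilde Q_i$. The sets $\Omega_i:=G/\Gamma(N_i)$ with the maps $\gamma\mapsto\gamma\tilde Q_i$ form a generic sequence. By Proposition~\ref{main}(1), for large $i$ every invariant function on $\tilde Y_{\Omega_i}$ lies in $\cC(\Omega_i)$. Apply this to the indicator function of the orbit of $((y_i,\tilde Q_i),1)$. It follows that this orbit contains $((y_i',\tilde Q_i),1)$. So $y_i'\in\Gamma(N_i)y_i$, a contradiction. This proves the claim.

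Now start with $E^k$, adjoin its exceptional subgroups, then theirs, and so on. The dimension drops at each step, so we obtain a finite set $\cS$. If $\Sigma\in\cS$ is minimal with $P\in\Sigma$, then $P$ lies in no exceptional subgroup of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
We use the comparison principle of Brooks and Burger: a family of subgroups of finite index in $G$ has $\lambda_1$ bounded below if and only if its coset graphs are expanders (see \cite{Br}, \cite[Ch.~4]{Lu} and, for surfaces with cusps, \cite{EHK}). The number $\lambda_1$ is unchanged by conjugation in $\GL_2^+(\RR)$ and does not decrease when the group is enlarged. By Lemma~\ref{hurwitz} it is therefore enough to prove the following for any equivariant covering $\pi:Y\to U$. The sets $G/(\Stab(y)\cap\Gamma(n))$, for $\pi(y)$ a torsion point and $n\geq1$, form a family of expanders.

Suppose not. Then there are $y_i$, $n_i$ and almost invariant functions $f_i$ of norm $1$ and mean zero on $G/(\Stab(y_i)\cap\Gamma(n_i))$. We replace $Y$ by $Y\times E$ and $y_i$ by $(y_i,(1/i,0))$, and pull back $f_i$. This ensures that the order of $P^{(i)}:=\pi(y_i)$ tends to infinity.

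By a diagonal argument we may assume that each form vanishes at $P^{(i)}$ either for all large $i$ or for no large $i$. The forms of the first kind are a finitely generated group $K$. Let $\Sigma=E^j\times F$ be its zero set, split as in \eqref{product}. For large $i$ we have $P^{(i)}=(Q_i,e_i)\in\Sigma$, so $j\geq1$. By the choice of $K$, every nonzero form on $E^j$ vanishes at only finitely many $Q_i$.

Define $\tilde Y$, $\tilde Q_i$, $N_i$ and $\Omega_i$ as in the previous proof. The orbit of $((y_i,\tilde Q_i),1)$ in $\tilde Y_{\Omega_i}$ is $G/(\Stab(y_i)\cap\Gamma(N_i))$. Pull back $f_i$ to this orbit, extend it by zero and normalize. The resulting functions are almost invariant and orthogonal to all invariant functions. This contradicts Proposition~\ref{main}(2).
\end{proof}

\section{Averages along two twists}\label{averages}

In this section we prove Proposition~\ref{angle}. In \ref{full} we bound the dimension of a congruence representation from below and deduce part 1. In \ref{escape} we show that a certain random walk avoids hyperplanes, and in \ref{short} we deduce part 2.

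The method of \ref{escape} and \ref{short} is that of Bourgain and Gamburd \cite{BG}, which uses the multiplicity argument of Sarnak and Xue \cite{SX}. Closely related estimates for the action on the projective line appear in \cite{Bo}, \cite{MMS} and \cite{Zh}. We need a norm that is small, and not only smaller than $1$. For this reason the expansion theorem for a fixed generating set \cite{BV} is not enough.

Put $G_N:=\SL_2(\ZZ/N\ZZ)$. The \emph{level} of a congruence representation is the least $N$ such that it factors through $G_N$. It suffices to prove both estimates for the irreducible representations whose level exceeds some $N_0$, since we can then take $q=N_0!$.

\subsection{Averages over a full period}\label{full}

\begin{lem}\label{dim}
An irreducible congruence representation $\rho$ of sufficiently large level $N$ has dimension at least $N^{3/4}$.
\end{lem}

\begin{proof}
This is well known. We have $\rho=\bigotimes\rho_p$, where $\rho_p$ has level $p^e$, the exact power of $p$ dividing $N$. The conjugates of $T^{p^{e-1}}$ generate $\Gamma(p^{e-1})/\Gamma(p^e)$. So $\rho_p(T)$ has an eigenvalue $\zeta$ of order $p^e$. Conjugating by diagonal matrices shows that $\zeta^{t^2}$ is an eigenvalue for every unit $t$. Hence $\dim\rho_p\geq p^e/8$. The claim follows since $N$ has $o(\log N)$ distinct prime factors.
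\end{proof}

\begin{proof}[Proof of Proposition \ref{angle}(1)]
Choose $u_1,u_2\in\langle u\rangle$ and $v_1,v_2\in\langle v\rangle$ independently and uniformly in $G_N$. In the regular representation of $G_N$ we have
\[\tr\bigl((\Pi_u\Pi_v\Pi_u)^2\bigr)=|G_N|\cdot\Prob(u_1v_1u_2v_2=1).\]
Multiplying out shows that $T^\alpha T'^{\,\beta}T^\gamma T'^{\,\delta}=1$ in $G_N$ implies $\alpha=-\gamma$, $\delta=-\beta$ and $\beta\gamma=0$. There are at most $N\,t(N)$ solutions, where $t(N)$ is the number of divisors of $N$. Both $u$ and $v$ have order at least $N/w$, and $|G_N|\leq N^3$. So the trace is at most $w^4t(N)$.

An irreducible $\rho$ of level $N$ occurs $\dim\rho$ times in the regular representation. Hence in $\rho$ we have, for large $N$,
\[\|\Pi_u\Pi_v\|^4\leq w^4\,t(N)\,N^{-3/4},\]
and this tends to $0$.
\end{proof}

\subsection{Escape from hyperplanes}\label{escape}

Since $w\geq2$, the group $\Delta:=\langle u,v\rangle$ is free on $u$ and $v$. Fix $R\geq\max\{52^2,(w+1)^3\}$. Let $\tau$ be the law of $v^{-s}u^{r-r'}v^{s'}$, where $r,r',s,s'$ are independent and uniform in $\{1,\ldots,R\}$. It is symmetric, and
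\begin{equation}\label{tau}
\rho(\tau)=(M_{u,R}M_{v,R})^*(M_{u,R}M_{v,R}).
\end{equation}
Let $x_l$ denote a random element with law $\tau^{*l}$.

\begin{lem}\label{walk}\leavevmode
\begin{enumerate}
\item For $l\geq 1$ and $x\in\Delta$ we have $\Prob(x_l=x)\leq4^lR^{-l-1}$.
\item For $l\geq1$ and every proper subspace $W$ of $M_2(\RR)\oplus\RR$ we have
\[\Prob\bigl((x_{4l},1)\in W\bigr)\leq2R^{-l/32}.\]
\item Let $N_1$ be large in terms of $R$, and let $m\geq\log N_1/\log R$. Let $t\in\ZZ$, and let $A\in M_2(\ZZ)$ be nonzero modulo every prime factor of $N_1$. Then
\[\Prob\bigl(\tr(Ax_m)\equiv t\bmod N_1\bigr)<N_1^{-1/3000}.\]
\end{enumerate}
\end{lem}

\begin{proof}\leavevmode
\teil{1.} Write $x_l=g_0g_1\cdots g_{2l}$ with independent factors $g_i\in C_i$, where $C_i=\langle v\rangle$ for even $i$ and $C_i=\langle u\rangle$ for odd $i$. Each $g_i$ takes any given value with probability at most $1/R$. The cosets
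\[C_0,\quad g_0C_1,\quad g_0g_1C_2,\quad\ldots,\quad x_lC_{2l+1}\]
are a walk of $2l+1$ steps in the tree of the free product $\langle u\rangle*\langle v\rangle$. Given the past, each neighbour is chosen with probability at most $1/R$. At most one neighbour is closer to the vertex $xC_{2l+1}$. To end at this vertex, the walk has to move closer at least $l+1$ times. The probability of this is at most $\binom{2l+1}{l+1}R^{-l-1}\leq4^lR^{-l-1}$.

\teil{2.} Let $y,y'$ be independent copies of $x_l$. Then $y'y^{-1}$ has word length at most $6lR$ in $u$ and $v$. A cyclic subgroup $C$ of $\Delta$ has at most $12lR+1$ such elements. By part 1,
\[\Prob(y'y^{-1}\in C)\leq13\,l\,4^lR^{-l}\leq(52/R)^l\leq R^{-l/2}=:\delta .\]

Let $\Delta$ act on $M_2(\RR)\oplus\RR$ by left multiplication on the first summand, and put $e:=(I,1)$. The orbit $\Delta e$ spans the whole space, since $\Delta$ is Zariski dense in $\SL_2$. So a proper subspace $W$ that meets $\Delta e$ is not $\Delta$-invariant. Its stabilizer in $\Delta$ is then not Zariski dense. It is therefore virtually solvable and, being free, cyclic.

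Let $p_j$ be the supremum of $\Prob(x_{jl}e\in W)$ over all $W$ of dimension at most $j$. Then $p_0=0$. For $1\leq j\leq4$ take such a $W$ that meets $\Delta e$, and write $x_{jl}=yz$ with $z$ independent of $y$ and $y'$. The Cauchy--Schwarz inequality in $z$ gives
\[\Prob(yze\in W)^2\leq\Prob\bigl(ze\in y^{-1}W\cap y'^{-1}W\bigr)\leq p_{j-1}+\delta ,\]
because the intersection has dimension less than $j$ unless $y'y^{-1}$ stabilizes $W$. By induction $p_j\leq2\delta^{2^{-j}}$. The case $j=4$ is the claim.

\teil{3.} Put $l:=\lfloor\log N_1/(65\log R)\rfloor$. Write $x_m=x_{4l}y$ with independent factors and condition on $y$. This replaces $A$ by $yA$, so we may assume that $m=4l$.

Elements of the support of $\tau$ have norm at most $(1+wR)^3\leq R^4$. So the entries of $x_{4l}$ are at most $R^{16l}$ in absolute value. Take any five values $x$ of $x_{4l}$ that satisfy the congruence. The five vectors $(x,1)\in\ZZ^5$ are annihilated modulo $N_1$ by a linear form whose coefficients generate the unit ideal of $\ZZ/N_1\ZZ$. So their determinant is divisible by $N_1$. Its absolute value is at most $120R^{64l}<N_1$, so it is zero.

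Hence all these vectors lie in one proper subspace. By part 2 the probability is at most $2R^{-l/32}\leq2R^{1/32}N_1^{-1/2080}$.
\end{proof}

\subsection{Averages of bounded length}\label{short}

We use the $\ell^2$-flattening theorem of \cite[\S2]{Zh}. It extends results of \cite{BG} for prime $N$ and of \cite{BGS} for squarefree $N$. Here $\|\theta\|_2^2=\sum_x\theta(x)^2$.

\begin{thm}[Zhang]\label{zhang}
For all $\alpha,\kappa>0$ there are $\beta,\xi>0$ with the following property. Let $\theta$ be a probability measure on $G_N$ with $\|\theta\|_2>N^{-3/2+\alpha}$. Suppose that
\[\theta\{x\mid\tr(Ax)\equiv t\bmod N_1\}<N_1^{-\kappa}\]
for all divisors $N_1>N^\beta$ of $N$, all $t$, and all $A\in M_2(\ZZ/N\ZZ)$ that are nonzero modulo every prime factor of $N$. Then $\|\theta*\theta\|_2<N^{-\xi}\|\theta\|_2$.
\end{thm}

We need it only for large $N$ and symmetric $\theta$.

\begin{proof}[Proof of Proposition \ref{angle}(2)]
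Take $\alpha=1/4$ and $\kappa=1/3000$, and put $J:=\lceil2/\xi\rceil$. The numbers $\beta$, $\xi$ and $J$ do not depend on $R$.

Let $N$ be large in terms of $R$ and put $m:=\lceil\log N/\log R\rceil$. Let $\theta_j$ be the image of $\tau^{*2^jm}$ in $G_N$. By Lemma~\ref{walk}(3) every $\theta_j$ satisfies the non-concentration hypothesis of Theorem~\ref{zhang}. The norms $\|\theta_j\|_2\leq1$ do not increase with $j$. As long as they exceed $N^{-5/4}$, they drop by a factor $N^{-\xi}$ at each step. Hence $\|\theta_J\|_2\leq N^{-5/4}$.

Let $\rho$ be irreducible of level $N$. Since $\rho(\tau)$ is self-adjoint, Plancherel's formula and Lemma~\ref{dim} give
\[\|\rho(\tau)\|^{2^Jm}=\|\rho(\theta_J)\|\leq\Bigl(\frac{|G_N|}{\dim\rho}\Bigr)^{1/2}\|\theta_J\|_2\leq N^{9/8-5/4}=N^{-1/8}.\]
We have $m\leq2\log N/\log R$. With \eqref{tau} we obtain
\[\|M_{u,R}M_{v,R}\|\leq R^{-2^{-J-5}}.\]
Choose first $R$ so that this is at most $\eta$, and then $N_0$.
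\end{proof}

\section{Some examples}

\subsection{Simple branching}\label{simple}

Let $g\geq2$, $d\geq2$ and $k=2g-3$. Let $Y\subseteq\cH_{d,k}$ consist of the coverings that are surjective on fundamental groups and have exactly one ramification point, of index two, over each of $P_0,\ldots,P_k$. Their surfaces lie in the principal stratum $\cH(1,\ldots,1)$. Let $H_{g,d}$ be the degree of $Y\to U$.

The sign of the monodromy defines a double covering of $E$. It is dual to a class in $H_1(E,\{P_0,\ldots,P_k\};\ZZ/2\ZZ)$. Represent this class by an integral chain $c$. Then $\partial c=\sum n_jP_j$ with all $n_j$ odd. Put
\[Q:=\frac12\int_c dz-\sum_{j}\frac{n_j-1}{2}\,P_j\in E .\]
This point does not depend on $c$. It is continuous on $Y$ and $G$-equivariant, and it satisfies $2Q=P_1+\cdots+P_k$.

\begin{prop}\label{parity}
There is an $m=m(g,d)$ with the following property. Let $y\in Y$ lie over a torsion point $P$ such that $\ell(P)\neq0$ for all forms with $0<\|\ell\|_\infty\leq m$. Then $y'\in Y$ lies in the orbit of $y$ if and only if its pair $(P',Q')$ lies in the orbit of $(P,Q)\in E^{k+1}$. Moreover, $\Stab(P,Q)$ is the smallest congruence group containing $\Stab(y)$, and the index of $\Stab(y)$ in it is $H_{g,d}/4$.
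\end{prop}

\begin{proof}
Choose $m$ so that $P$ lies in no member of $\cS$ other than $E^k$. The pairs $(P,Q)$ with $2Q=\sum P_j$ form a connected covering of $E^k$ of degree $4$. So linked points have the same $Q$. By Corollary~\ref{meaning} it suffices to show that $Y^\flat_{E^k}$ is connected of degree at most $4$. We therefore show that $Y$ is connected and that the image $\Lambda'$ of $\pi_1(Y)$ in $\pi_1(E^k)=\ZZ^k\otimes\ZZ^2$ has index at most $4$.

We use the following model. Take $g-1$ disjoint short segments on one vertical line in a small disc in $E$. Lift the disc to the torus $\RR^2/(\ZZ\times(d-1)\ZZ)$. Cut this torus and a copy of $E$ along the segments and glue them crosswise. After numbering the branch points and translating $P_0$ to $0$ we obtain a point of $Y$.

By Gabai and Kazez \cite{GK}, the simply branched coverings of $E$ of given genus and degree that are surjective on fundamental groups form a connected space when the branch points are unordered. All braids supported in the disc preserve the model. So all its numberings lie in one component, and $Y$ is connected.

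In the model, a horizontal circle avoiding the branch points has monodromy of order two if it meets a segment, and trivial monodromy otherwise. Choose integers $r_j$, with $r_0=0$, that have the same parity at the two ends of each segment. Slide the horizontal circle through $P_j$ exactly $r_j$ times along itself. The resulting homeomorphism of $E$ is a product of powers of horizontal Dehn twists, each of which lifts to the model. So we obtain a closed path in $Y$, of class $(r_1,\ldots,r_k)\otimes(1,0)$.

Varying the numbering, we see that $\Lambda'$ contains $2e_j\otimes(1,0)$ and $(e_j+e_{j'})\otimes(1,0)$ for all standard basis vectors $e_j,e_{j'}$ of $\ZZ^k$. Since $Y$ is connected, $\Lambda'$ is $G$-invariant. So it contains all $(x_1,\ldots,x_k)\in(\ZZ^2)^k$ with $\sum x_j\in2\ZZ^2$, and these form a subgroup of index $4$.
\end{proof}

\begin{ex}
Let $g=2$ and let $P_1$ have order $N>m(2,d)$. If $N$ is even, then $Q$ has order $2N$. If $N$ is odd, then $Q$ has order $N$ or $2N$. The points of a given order in $E$ form one $G$-orbit, and exchanging the two branch points replaces $Q$ by $-Q$. So there is one Teichm\"uller curve for even $N$ and there are two for odd $N$. This is what the parity conjecture predicts. Duryev \cite{Du} proved it for $d\leq5$, and for prime $d$ with $N$ large, also by letting $G$ act on the space of coverings of a fixed torus. For $d\geq3$ one has $H_{2,d}=\frac13(d-1)|G_d|>4$ by \cite{EMS}, so the groups $\Stab(y)$ are not congruence groups.
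\end{ex}

\subsection{Rational points on an origami}

Let $O$ have period lattice $\Lambda=\ZZ^2$ and put $X:=\bar X\setminus p^{-1}(0)$. Choose a free subgroup $\Gamma$ of finite index in $\Gamma(O)$ and lift it to a group of affine maps of $X$. Then $G\times_\Gamma X^k$ is an equivariant covering of $(E\setminus\{0\})^k$. Since $\pi_1(X)\to\ZZ^2$ is onto, any two points of $X^k$ in the same fibre are $E^k$-linked.

By Theorem~\ref{orbits}, the affine group of $O$ can therefore move any $k$-tuple over a torsion point $P\in E^k$ to any other $k$-tuple over $P$, unless $P$ satisfies one of finitely many nontrivial linear relations.

\subsection{Solvable monodromy}

\begin{cor}\label{solvable}
Fix $g$ and $m$. The conclusion of Theorem~\ref{gap} holds for the family of all origamis of genus $g$ whose monodromy group has no subquotient isomorphic to the alternating group $A_m$. In particular it holds for those with solvable monodromy group.
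\end{cor}

\begin{proof}
We bound the primitive degree $d$. We may assume $g\geq2$. Factor the map $\varphi$ of Lemma~\ref{hurwitz} as $\bar X\to\bar X_1\to E$, where the second map is indecomposable of degree $d_1\geq2$. It is ramified, because $\varphi$ is surjective on fundamental groups. So $\bar X_1$ has genus at least $2$, and $d\leq(g-1)d_1$ by the Riemann--Hurwitz formula.

The monodromy group of $\bar X_1\to E$ is a subquotient of that of $O$. It is a primitive permutation group and contains a nontrivial element moving at most $4g-4$ points. By Jordan's theorem on the minimal degree \cite[\S3.3]{DM}, it contains $A_{d_1}$ once $d_1$ is large in terms of $g$. Hence $d_1$ is bounded in terms of $g$ and $m$.
\end{proof}

\subsection{The size of the generators and the gonality}

\begin{cor}
Fix $g$ and $d$. There are $C,c>0$ such that the following holds for every origami $O$ as in Theorem~\ref{gap}. Let $j$ be the index of the image of $\Gamma(O)$ in $\mathrm{PSL}_2(\ZZ)$.
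\begin{enumerate}
\item The coset representatives and generators returned by the algorithm of \cite{Sc} have word length at most $C\log(2j)$ and entries of absolute value at most $(2j)^C$.
\item The compactification of $\HH/\Gamma(O)$ has gonality at least $cj$.
\end{enumerate}
\end{cor}

\begin{proof}\leavevmode
\teil{1.} Let $S$ and $T$ be the standard generators used in \cite{Sc}. By expansion there is a $c'>0$ such that $|A\cup AS\cup AT|\geq(1+c')|A|$ for every set $A$ of at most $j/2$ cosets. The same holds with $S^{-1}$ and $T^{-1}$. So any coset is reached from any other by a positive word of length $O(\log(2j))$. The algorithm searches the positive words breadth first, so its representatives are that short. Each generator is, up to sign, a representative times one letter times the inverse of a representative. The bound on the entries follows.

\teil{2.} The gonality is at least $\lambda_1j/24$, see \cite{Ab}.
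\end{proof}

\subsection{Remarks}

The constant $\varepsilon$ and the set $\cS$ come from arguments by contradiction, and we have not made them explicit.

By \cite{EM}, Theorem~\ref{gap} fails if both bounds are dropped. We do not know whether the bound on the genus alone is enough. Our proof uses the bound on $d$ to find a fixed power of $T$ that preserves all horizontal sheets, and to keep the number of cells bounded. By the proof of Corollary~\ref{solvable}, a sequence of origamis of fixed genus with $\lambda_1\to0$ would have to involve arbitrarily large alternating groups.

\end{document}
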